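# Global solutions and shocks for small elastic waves without the null condition

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Small disturbances of a homogeneous, isotropic, hyperelastic medium filling three-dimensional space travel as pressure waves and as slower shear waves. Sideris [17] and Agemi [2] proved that they remain smooth for all time if the self-interaction of pressure waves vanishes to leading order. This null condition is an equality among the elastic constants, so a generic material violates it.

We determine which small solutions are global for such a material. The shear part of the data may be prescribed freely. There is then exactly one small pressure part for which the solution is global, and every other choice leads to a shock. Along the resulting graph, the total change of volume is a fixed multiple of the energy. Unless this multiple is zero, every nontrivial small solution with compactly supported data therefore breaks down, even if it starts as a pure shear wave. No symmetry or nondegeneracy is assumed of the data.

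Without the null condition, John proved blowup in spherical symmetry [9] and almost global existence in general [10]; see also [11], [13]. It was suggested in [17] that blowup should persist without symmetry. Planar elastic shocks are studied in [5]. Outside of symmetry, shock formation goes back to Alinhac [4] and Christodoulou [7], and Speck [18] treated nearly plane waves for a class of two-speed systems. Klainerman, Wang, Yang, and Yu [12] recently proved blowup for small compactly supported irrotational flows, and they anticipate similar results elsewhere in continuum mechanics. In the other direction, global solutions of single-speed equations without a null condition were constructed by Yu [19] and, in spherical symmetry, by Abbrescia, Speck, and Yu [1]. For the Euler equations these rely on a slowly decaying tail of favorable sign. The solutions found here have finite energy, and they exist because their pressure radiation is cancelled. Scattering under the null condition is due to Zha [20].

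The existence proof prescribes the shear part at $t=0$ and the pressure part at $t=\infty$, as in the Lyapunov–Perron construction of stable manifolds. The weighted estimates of [11], [17] do not reach the highest derivatives, so the main difficulty is to solve this two-point problem without loss of regularity. This is done by duality in Proposition 3.1. The blowup proof uses characteristic coordinates, as in [4], [7], and the good unknown of Alinhac [3]. The volume identity expresses a nonlinear memory effect, analogous to the one found for gravitational waves in [6].

After stating the results, we collect the decay estimates in Section 2. Global existence, shock formation, and the volume identity occupy Sections 3, 4, and 5.

1.1. *Notation.* Write $r=|x|$, $\omega=x/r$, $\partial=(\partial_t,\nabla)$, and $\langle\rho\rangle=(1+\rho^2)^{1/2}$. Our fields are pairs $W=(v,G)$ of a vector and a matrix, with $(\nabla v)^i_\ell=\partial_\ell v^i$ and $(\operatorname{div}G)^i=\partial_\ell G^i_\ell$. The wave speeds will be $c_1=1>c_2>0$. Set
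$$\mathbb AG=c_2^2G+(1-c_2^2)(\operatorname{tr}G)I,\qquad W\cdot W'=v\cdot v'+\mathbb AG:G'.$$
The associated $L^2$ product and norm are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$.

Let $\widetilde\Omega$ denote the generators of the rotations $W\mapsto(Ov(O^Tx),OG(O^Tx)O^T)$, and let $S=t\partial_t+r\partial_r$. Put $\Gamma=(\nabla,\widetilde\Omega,S)$ and $\Lambda=(\nabla,\widetilde\Omega,r\partial_r)$. Ordered products are written $\Gamma^a$, $\Lambda^a$. At a given time, define
$$\|W\|_{k,\theta}^2=\sum_{|a|\le k}\|\langle t+r\rangle^{-\theta}\Gamma^aW\|^2,\qquad \|W\|_k=\|W\|_{k,0}.$$
The data space $X^k$ consists of the fields $(v,\nabla u)$ for which $\|W\|_{X^k}^2=\sum_{|a|\le k}\|\Lambda^aW\|^2$ is finite.

The Helmholtz decomposition of $v$ and $u$ gives an orthogonal splitting $W=W_1+W_2$, $W_\alpha=\Pi_\alpha W$. The *pressure part* $W_1$ has $v,u$ curl free, and the *shear part* $W_2$ has $v,u$ divergence free. The $\Pi_\alpha$ commute with $\Gamma$ and $\Lambda$.

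1.2. *The equations of motion.* Let $\sigma(F)$ be a smooth, frame indifferent, isotropic stored energy function. Consider deformations $\varphi=\lambda x+u$, with $\lambda>0$, that solve $\partial_t^2\varphi=\operatorname{div}D\sigma(\nabla\varphi)$. We assume that the speeds at $\lambda I$ satisfy $c_1>c_2>0$, as they do in [17], and we rescale time so that $c_1=1$.

By isotropy, the Hessian of $\sigma$ at $\lambda I$ is a combination of $|G|^2$, $(\operatorname{tr}G)^2$, and $\operatorname{tr}G^2$. Subtract from $\sigma(\lambda I+G)$ an affine function and a multiple of the null Lagrangian $(\operatorname{tr}G)^2-\operatorname{tr}G^2$. This does not change the equations, and it leaves
$$\Sigma(G)=\tfrac12\mathbb AG:G+\tfrac16B(G,G,G)+O(|G|^4),\qquad B=D^3\sigma(\lambda I),$$
with $\Sigma(OGO^T)=\Sigma(G)$. Write $D\Sigma(G)=\mathbb AG+N(G)$. Then $U=(v,G)=(\partial_tu,\nabla u)$ solves

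(1.1) $$\partial_tv=\operatorname{div}(\mathbb AG+N(G)),\qquad \partial_tG=\nabla v.$$

The energy $E=\int\big(\frac12|v|^2+\Sigma(G)\big)dx$ is conserved, and it is comparable to $\|U\|^2$ when $G$ is small. We use the standard local existence, uniqueness, and continuation theory for symmetric hyperbolic systems [16].

Two constants of the material will matter:
$$\gamma=\tfrac12B(\omega\otimes\omega,\omega\otimes\omega,\omega\otimes\omega),\qquad \kappa=\int_{S^2}\frac{B(\omega\otimes\omega,\eta\otimes\xi,\eta\otimes\xi)}{1-c_2\,\xi\cdot\omega}\,d\omega,$$
where $\xi,\eta$ are orthonormal. By isotropy they do not depend on the choice of vectors. The null condition of [2], [17] is $\gamma=0$.

1.3. *The main theorems.* We say that a solution *forms a shock* if the following holds for some $T<\infty$. There is a domain of determinacy of the data in $\{0\le t<T\}$ on which the solution is classical and $U$ is uniformly small, while $\sup|\nabla U(t)|\to\infty$ as $t\to T$. By local uniqueness, no $C^2$ displacement with the same data then exists on $[0,T]\times\mathbb R^3$.

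Below, the large integer $K$ and the small numbers $b,\varepsilon_0>0$ depend only on the material and on $\lambda$.

THEOREM 1.1. *For every shear datum $s$ with $\|s\|_{X^{K+4}}=\varepsilon\le\varepsilon_0$, there is a pressure datum $\Psi(s)\in X^K$ such that the solution of* (1.1) *with $U(0)=s+\Psi(s)$ is global. It satisfies*
$$\|U(t)\|_K\le2\varepsilon,\qquad \|U_1(t)\|_K\le C\varepsilon^{3/2}\langle t\rangle^{-1/5},$$
*and it converges in $L^2$ to a free shear wave.*

THEOREM 1.2. *Assume $\gamma\ne0$ and $\|U(0)\|_{X^K}\le2\varepsilon_0$. Exactly one of the following holds:*

(i) *The solution is global and converges in $L^2$ to a free shear wave.*

(ii) *The solution forms a shock.*

*Any two solutions of type* (i) *satisfy*

(1.2) $$\|\langle r\rangle^{-b/2}(U-U')(0)\|\le C\|\langle r\rangle^{-b/2}(U_2-U_2')(0)\|.$$

*In particular, if $\|U_2(0)\|_{X^{K+4}}\le\varepsilon_0$, the solution is global if and only if $U_1(0)=\Psi(U_2(0))$.*

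THEOREM 1.3. *Under the hypotheses of Theorem* 1.2, *every global solution with $\operatorname{div}u(0)\in L^1$ satisfies*
$$\int_{\mathbb R^3}\operatorname{div}u(0,x)\,dx=-\frac{\kappa E}{8\pi c_2^2}.$$
*Hence, if $\kappa\neq0$, every nonzero datum with $\|U(0)\|_{X^K}\le2\varepsilon_0$ and $\int\operatorname{div}u(0)\,dx=0$ forms a shock. This includes all such data whose displacement is compactly supported or divergence free.*

*Note.* Take $\lambda=1$, Lamé constants $\lambda_0,\mu_0$, and Landau's third order constants $\mathsf A,\mathsf B,\mathsf C$. Expanding the energy gives $\gamma=\frac32(\lambda_0+2\mu_0)+\mathsf A+3\mathsf B+\mathsf C$. The numerator in $\kappa$ is
$$\lambda_0+\mathsf B+(2\mu_0+\mathsf A/2)\big[(\omega\cdot\xi)^2+(\omega\cdot\eta)^2\big].$$
Thus $\gamma\kappa\ne0$ off two planes in $(\mathsf A,\mathsf B,\mathsf C)$. Both constants are positive for the St. Venant–Kirchhoff material with $\lambda_0\ge0$.

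*Note.* We do not decide whether compactly supported data can be global when $\kappa=0$. In case (ii), nothing is asserted outside the domain of determinacy.

## 2. Preliminaries

Throughout, $0<b\le1/100$ and $\theta\in\{0,b/2\}$. Put $c_0=\frac18\min(c_2,1-c_2)$ and
$$D_\alpha=\{|r-c_\alpha t|\le c_0t\},\qquad m=\langle t+r\rangle^{-1-b}+\langle t+r\rangle^{-2}\big((1-4c_0)t-r\big)_+ .$$
The weight $m$ is $O(\langle t+r\rangle^{-1})$, and it decays faster near and outside the pressure cone.

2.1. *The linear operator.* Write (1.1) as $\partial_tU+A(U,\nabla)U=0$, where
$$A(U,\xi)(v',G')=-\big((D^2\Sigma(G)G')\xi,\ v'\otimes\xi\big).$$
For small $U$, the matrix $H(U)=\operatorname{diag}(I,\mathbb A^{-1}D^2\Sigma(G))$ is a positive symmetrizer, and $H(0)=I$.

The eigenvalues of $A(0,\omega)$ are $\pm1,\pm c_2,0$. Let $\pi_\alpha(\omega)$ be the eigenprojection for $c_\alpha$. It commutes with $\widetilde\Omega$, $\partial_r$, and $S$. The range of $\pi_1$ is spanned by $e=(-\omega,\omega\otimes\omega)$, and that of $\pi_2$ consists of the vectors $(-c_2\eta,\eta\otimes\omega)$ with $\eta\perp\omega$. The largest eigenvalue $c(U,\xi)$ of $A(U,\xi)$ is simple, and

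(2.1) $$c(0,\xi)=|\xi|,\qquad D_Uc(0,\omega)e=\gamma.$$

Set $\mathcal A=A(0,\nabla)$ and $\mathcal L_0=\partial_t+\mathcal A$. Then $\mathcal L_0$ commutes with $\nabla$ and $\widetilde\Omega$, and $\mathcal L_0S=(S+1)\mathcal L_0$. Call $W$ *admissible* if $G$ is a gradient and $\partial_tG=\nabla v$. This property is preserved by $\Gamma$ and $\Pi_\alpha$. For admissible $W$ let
$$[W]_{k,\theta}=\|W\|_{k,\theta}+\langle t\rangle\|\mathcal L_0W\|_{k-1,\theta},\qquad [W]_k=[W]_{k,0}.$$
The $\Pi_\alpha$ are bounded in these norms, since $\langle t+r\rangle^{-2\theta}$ is an $A_2$ weight uniformly in $t$ [8].

We will also need the regularized equation

(2.2) $$\mathcal L_0U=\big(\vartheta(t)\operatorname{div}JN(JG),\,0\big).$$

Here $\vartheta$ and its derivatives under $\partial_t$ and $t\partial_t$ are bounded. The operator $J$ is either the identity or a radial mollifier of radius $\nu\le c_0/10$. It commutes with $\nabla,\widetilde\Omega,\Pi_\alpha$. Its iterated commutators with $S$ are convolutions with the same support and bounded $L^1$ norm, and we denote these by $J$ too. All our weights vary slowly on the scale $\nu$. Pointwise bounds for terms containing $J$ are understood up to averaging each factor on this scale. Constants never depend on $\nu$ unless this is stated.

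For a small field $Q(t,x)$ of symmetric bilinear forms on matrices, put $(Q\nabla G)^i=Q^{ij}_{\ell m}\partial_\ell G^j_m$ and
$$\mathcal LW=\mathcal L_0W-\big(J(Q\nabla JG),0\big),\qquad \langle W,W'\rangle_Q=\langle W,W'\rangle+\int Q(JG,JG')\,dx.$$
Integration by parts gives, for arbitrary fields,

(2.3) $$\frac d{dt}\langle W,W'\rangle_Q=\langle\mathcal LW,W'\rangle_Q+\langle W,\mathcal LW'\rangle_Q+O\Big(\int|\partial Q||W||W'|\,dx\Big).$$

For a scalar function $\chi$ we have $[\mathcal L,\chi]W=\chi_tW+O(|\nabla\chi||W|)$. Indeed, the kernels of $[J,\chi]$ and $\nabla J$ have mass $O(\nu|\nabla\chi|)$ and $O(1/\nu)$.

2.2. *Weighted estimates.* The next lemma adapts estimates of [11], [17].

LEMMA 2.1. *Let $W$ be admissible and $\varpi=\langle t+r\rangle^{-\theta}$. Then*

(2.4a) $$\|\varpi\langle r-c_\alpha t\rangle\nabla W_\alpha\|\lesssim[W]_{1,\theta},$$

(2.4b) $$\varpi\langle t+r\rangle|W|\lesssim[W]_{3,\theta},$$

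(2.4c) $$\varpi r\big(\langle r-c_\alpha t\rangle^{1/2}|W_\alpha|+r^{1/2}|(1-\pi_\alpha)W_\alpha|\big)\lesssim[W]_{3,\theta}\quad\text{for }r\ge c_0\langle t\rangle,$$

(2.4d) $$r^2|W|^2\lesssim\|W\|_2\|\nabla W\|_2.$$

*Proof.* For the first three bounds we may take $W=W_\alpha$. Then $\operatorname{div}\mathbb AG=c_\alpha^2\operatorname{div}G$. Write $\equiv$ for equality modulo $O(|\Gamma^{\le1}W|+t|\mathcal L_0W|)$. The formulas for $Sv$ and $SG$, together with the fact that $G$ is a gradient, give
$$c_\alpha^2t\operatorname{div}G+r\partial_rv\equiv0,\qquad t\partial_rv+r\operatorname{div}G\equiv0,\qquad (t+r)(\nabla-\omega\partial_r)v\equiv0.$$
Hence $|r-c_\alpha t|(|\nabla v|+|\operatorname{div}G|)\equiv0$. The identity $\|\nabla f\|^2=\|\operatorname{div}f\|^2+\|\operatorname{curl}f\|^2$, applied to the rows of $\varpi\langle r-c_\alpha t\rangle G$, now yields (2.4a).

For $r\ge c_0\langle t\rangle$ we also have $t(A(0,\omega)-c_\alpha)\partial_rW\equiv(r-c_\alpha t)\partial_rW$. So $\varpi r(1-\pi_\alpha)\partial_rW$ obeys the bound (2.4a) in that region. Radial integration and the Sobolev inequality on $S^2$ give
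$$r^2|f(x)|^2\lesssim\sum_{|a|\le2}\int_{|x'|\ge r}|\widetilde\Omega^af||\partial_r\widetilde\Omega^af|\,dx'.$$
This implies (2.4d). With $f=\varpi\langle r-c_\alpha t\rangle^{1/2}W$ and $f=\varpi r^{1/2}(1-\pi_\alpha)W$, it implies (2.4c).

It remains to prove (2.4b) for $r\le c_0\langle t\rangle$. For bounded $t$ this is the Sobolev inequality. For large $t$, cut $W$ off to $r\le3c_0t$, and use (2.4a) in $\|f\|_\infty^2\lesssim\|\nabla f\|\|\nabla^2f\|$. □

Apply (2.4b) for $r\le(1-5c_0)t$. Elsewhere apply (2.4c), except that (2.4d) is used for $W_1$ when $r\le2t$. We obtain

(2.5) $$[W]_3\le\delta,\quad \|W\|_2\|\nabla W_1\|_2\le\delta^2\langle t\rangle^{-2b}\quad\Longrightarrow\quad|W|\lesssim\delta m.$$

2.3. *The nonlinearity.* Suppose that $U$ is an admissible solution of (2.2), that $k\ge10$, and that $\|U\|_k$ is small.

LEMMA 2.2. *Let $Q=\vartheta DN(JG)$. For $|a|\le j\le2k-6$,*

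(2.6) $$[U]_{j,\theta}\lesssim\|U\|_{j,\theta},\qquad|\mathcal L\Gamma^aU|\lesssim|\Gamma^{\le k-3}U|\,|\Gamma^{\le j}U|.$$

*Proof.* By isotropy, $\widetilde\Omega$ obeys the chain rule on $N$. So $\mathcal L_0\Gamma^aU$ is a sum of products of at least two factors, of total order at most $|a|+1$. All factors but the highest have order at most $k-3$. The only term of order $|a|+1$ is the one included in $\mathcal L$. This gives the second bound.

Using (2.4b), the same count gives $[U]_{j,\theta}\lesssim\|U\|_{j,\theta}+[U]_k\|U\|_{j,\theta}$. Take first $j=k$, $\theta=0$, and absorb the last term. The general case follows. □

The next estimate is the nonresonance argument of [17], with the pressure self-interaction retained.

LEMMA 2.3. *For admissible $\Phi$ and $|a|\le k$,*

(2.7) $$|\langle\Phi,\mathcal L_0\Gamma^aU\rangle|\lesssim\langle t\rangle^{-3/2+3\theta}[\Phi]_{4,\theta}\|U\|_{k+4,\theta}^2+\sum_{|a'|+|a''|\le k}\int_{D_1}|\Phi_1||\nabla\Gamma^{a'}U_1||\Gamma^{a''}U_1|\,dx.$$

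*Proof.* We may assume $t\ge1$. Terms cubic in $U$ decay like $t^{-2+3\theta}$, by (2.4b). The others have the form $\int B^{ijk}_{\ell mn}v^i\,\partial_\ell G'^j_m\,G''^k_n\,dx$. Here $v,G',G''$ are components of $J\Phi$, $J\Gamma^{a'}U$, $J\Gamma^{a''}U$.

Outside $D_1\cup D_2$, use (2.4a) for the differentiated factor and (2.4b) for the last factor. This again gives $t^{-2+3\theta}$.

In $D_\alpha$, (2.4c) lets us replace each factor $W$ by $W_\alpha$, and further by $\pi_\alpha W_\alpha$. Likewise, (2.4b) lets us replace $\partial_\ell$ by $\omega_\ell\partial_r$. Each error is $O(t^{-3/2+\theta})$ pointwise and is multiplied by two factors in $L^2$. In $D_1$ the first replacement gives the last term of (2.7).

In $D_2$ we are left with $B(\eta\otimes\omega,\eta'\otimes\omega,\eta''\otimes\omega)$, where $\eta,\eta',\eta''\perp\omega$. This vanishes, because rotation by $\pi$ about $\omega$ changes its sign. □

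## 3. Proof of the existence theorem

3.1. *A two-point estimate.* In this subsection $\theta=b/2$, and
$$|||V|||^2=\int_0^\infty\!\!\int\langle t+r\rangle^{-1-2\theta}|V|^2\,dx\,dt.$$

PROPOSITION 3.1. *Let $|Q|+|\partial Q|\le\varepsilon m$, with $\varepsilon$ small depending on $b$. Let $V$ be admissible, continuous and bounded in $L^2$ for $t\ge0$, with $\mathcal LV=F$. Suppose that $V(t)\to0$ in $L^2(r\ge(1-3c_0)t)$ as $t\to\infty$. Then*
$$\sup_t\|V(t)\|_{0,\theta}+|||V|||\lesssim\|V_2(0)\|_{0,\theta}+|||F/m|||.$$

*Proof.* Apply (2.3) to $(1+\langle r\rangle+C_1t)^{-\theta}V$, with $C_1$ a large constant. The time derivative of the weight dominates both its spatial gradient and the term in $\partial Q$. Therefore

(3.1) $$\sup_t\|V(t)\|_{0,\theta}+|||V|||\lesssim\|V(0)\|_{0,\theta}+|||F/m|||.$$

It remains to estimate $V_1(0)$. Let $M$ be a large power of $2$, assume $\varepsilon M\le1$, and fix a dyadic $R\ge1$. We test $V_1(0)$ against a field $\phi$ supported in the ball $B_R$, with $\|\phi\|=1$.

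*Cutoffs.* Choose $\chi,\tilde\chi$, with gradients $O(\langle t+r\rangle^{-1})$, as follows.

- $\chi$ vanishes on $\{t+r\le3R/M\}$ and on $\{t\ge2MR,\ r\le(1-2c_0)t\}$. It equals $1$ outside $\{t+r\le4R/M\}\cup\{t\ge MR,\ r\le(1-c_0)t\}$.
- $\tilde\chi$ equals $1$ on the $2\nu$-neighborhood of $\operatorname{supp}\chi$. It vanishes on $\{t+r\le R/M\}$ and on $\{t\ge4MR,\ r\le(1-4c_0)t\}$.

When $R<M$, the conditions involving $R/M$ are omitted. Let $\tilde{\mathcal L}$ be the operator with coefficient $\tilde Q=\tilde\chi Q$, so that $\tilde{\mathcal L}(\chi V)=\mathcal L(\chi V)$. On $\operatorname{supp}\tilde\chi$,

(3.2) $$m\lesssim\langle t+r\rangle^{-1}\min\{1,(MR/\langle t+r\rangle)^b\}.$$

In particular $\int_0^\infty\|\partial\tilde Q\|_\infty\,dt\lesssim\varepsilon\log M$.

*The test function.* Extend $\Pi_1$ to all of $L^2$ as the orthogonal projection onto pressure data. It is a Fourier multiplier, homogeneous of degree zero. For $j=1,2,3$, solve
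$$\tilde{\mathcal L}\zeta^j=0,\qquad\zeta^j(0)=\partial_j\Delta^{-1}\Pi_1\phi,$$
and put $z=\sum_j\partial_j\zeta^j$. Then $z(0)=\Pi_1\phi$ and $\|\nabla\zeta(0)\|\lesssim1$. Hardy's inequality in Fourier space gives $\|\zeta(0)\|_{X^1}\lesssim R$.

We have $|\tilde{\mathcal L}\partial\zeta|\lesssim|\partial\tilde Q||\nabla\zeta|$. By (2.3), $\|\partial\zeta\|\lesssim1$, and both $\|\nabla\zeta\|^2$ and $\|\partial_t\zeta\|^2$ are constant up to $O(\varepsilon\log M)$. Moreover,
$$\|\nabla\zeta\|^2-\|\partial_t\zeta\|^2=\|\nabla\zeta\|^2-\|\mathcal A\zeta\|^2+O(\varepsilon)=(1-c_2^2)\|\nabla\zeta_2\|^2+O(\varepsilon).$$
Since $\zeta_2(0)=0$, it follows that

(3.3) $$\|z_2(t)\|\lesssim(\varepsilon\log M)^{1/2}.$$

Next, $|\tilde{\mathcal L}\Gamma\zeta|\lesssim(\langle t+r\rangle|\partial\tilde Q|+|\tilde Q|)|\nabla\zeta|$. So (3.2) gives $[\zeta]_1\lesssim R+R^bt^{1-b}$. By (2.4a), for $t\ge MR$,

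(3.4) $$\|z_1\|_{L^2(r\le(1-c_0/2)t)}+\|z_2\|_{L^2(r\ge(1-3c_0)t)}\lesssim(R/t)^b.$$

*The pairing.* Integrate (2.3) for $\langle z,\chi V\rangle_{\tilde Q}$ over $0\le t<\infty$. The term at infinity vanishes by hypothesis. The term at $t=0$ equals $\langle\phi,V_1(0)\rangle$, up to $O(\varepsilon\|V(0)\|_{0,\theta})$ and the contribution of $1-\chi$.

Put $n_R(V)^2=R^{-1}\iint_{t+r\le R}|V|^2$. On the shell $t+r\sim R'$, the Cauchy–Schwarz inequality bounds $\iint\langle t+r\rangle^{-1}|z||V|$ by $n_{2R'}(V)$ times the supremum in time of the $L^2$ norm of $z$ on the region concerned. Use (3.3) and (3.4) for the term $[\mathcal L,\chi]V$, and (3.2) for all other terms. With sums over dyadic $R'\geq1$, the result is
$$\begin{aligned}\|V_1(0)\|_{L^2(B_R)}\lesssim{}&\mathbf 1_{R\ge M}\big(\|V(0)\|_{L^2(B_{8R/M})}+n_{8R/M}(V)\big)+\varepsilon\|V(0)\|_{0,\theta}\\&+(\varepsilon\log M)^{1/2}n_{8MR}(V)+\sum_{R'\ge MR}(R/R')^bn_{R'}(V)\\&+\sum_{R'\ge R/M}(MR/R')^b\big(\varepsilon\, n_{R'}(V)+n_{R'}(F/m)\big).\end{aligned}$$

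Multiply by $R^{-\theta}$ and take the $\ell^2$ norm in $R$. We have
$$\sum_R R^{-2\theta}n_R(V)^2\approx|||V|||^2,\qquad\sum_R R^{-2\theta}\|f\|_{L^2(B_R)}^2\approx\|\langle r\rangle^{-\theta}f\|^2.$$
Since $b-\theta=\theta$, Young's inequality yields
$$\|V_1(0)\|_{0,\theta}\lesssim(M^{-\theta}+C_M\varepsilon^{1/2})\big(\|V(0)\|_{0,\theta}+|||V|||\big)+C_M|||F/m|||.$$
Insert (3.1). Choose $M$ large and then $\varepsilon$ small, and absorb the first term on the right. □

3.2. *Construction of the solution.* Fix $T\ge1$ and $\nu>0$. Take $\vartheta=\vartheta_0(t/T)$, where $\vartheta_0=1$ on $[0,\frac12]$ and $\vartheta_0=0$ on $[1,\infty)$. Cut $N$ off outside a neighborhood of $0$, and denote the right side of (2.2) by $\mathcal N(U)$. On $C([0,T];X^K)$ define
$$\mathcal KU(t)=e^{-t\mathcal A}s+\int_0^te^{(t'-t)\mathcal A}\Pi_2\mathcal N(U)\,dt'-\int_t^Te^{(t'-t)\mathcal A}\Pi_1\mathcal N(U)\,dt'.$$

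Suppose $U$ is bounded in $X^j$, $j\ge K$. Since $J$ is smoothing and (2.4d) applies to the low order factors, $\langle r\rangle\nabla^i\Lambda^a\mathcal N(U)$ is bounded in $L^2$ for $|a|\le j$ and every $i$. The bounds depend on $\nu$. Thus $\mathcal N(U)$ is bounded in $X^{j+1}$ and precompact in $X^j$. It follows that $\mathcal K$ is continuous and compact. It also follows that every solution of
$$U=\beta\,\mathcal KU,\qquad0\le\beta\le1,$$
lies in $C([0,T];X^{K+4})$.

Such a solution satisfies (2.2) with $\beta\vartheta$ in place of $\vartheta$, and it has $U_2(0)=\beta s$ and $U_1(T)=0$. We continue it for $t\ge T$ as a free shear wave. The following estimate is uniform in $T,\nu,\beta$.

LEMMA 3.1. *If $\|U\|_K+\langle t\rangle^{1/5}\|U_1\|_K\le3\varepsilon$ for all $t$, then*

(3.5) $$\|U_2\|_K^2\le\varepsilon^2+C\varepsilon^3,\qquad\|U_1\|_K^2\le C\varepsilon^3\langle t\rangle^{-2/5}.$$

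*Proof.* Take $\theta=b/2$, and use Section 2.3 with $k=K$. By (2.5), $|\Gamma^{\le K-3}U|\lesssim\varepsilon m$. Hence (2.6) gives $|\mathcal L\Gamma^aU|\lesssim\varepsilon m|\Gamma^{\le K+4}U|$ for $|a|\le K+4$.

A free shear wave of finite energy tends to zero in $L^2(r\ge(1-3c_0)t)$. So Proposition 3.1 applies to each $\Gamma^aU$. Summing over $a$ and absorbing the source terms, we get $\|U\|_{K+4,\theta}\lesssim\varepsilon$.

Now use (2.7) with $\Phi=\Gamma^aU_\alpha$, $|a|\le K$. In the integral over $D_1$, estimate the factor of lowest order in $L^\infty$ by (2.4d). If the differentiated factor is the high order one, use the local interpolation inequality
$$\|\nabla\Gamma^{a'}U_1\|_{L^2(D_1)}^2\lesssim\|U_1\|_K\,\langle t\rangle^\theta\|U\|_{K+2,\theta}.$$
In either case the integral is $O(\varepsilon^3\langle t\rangle^{-3/2+\theta})$. Thus
$$\Big|\frac d{dt}\|U_\alpha\|_K^2\Big|\lesssim\varepsilon^3\langle t\rangle^{-3/2+3\theta}.$$
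Integrate forward from $0$ when $\alpha=2$, and backward from $T$ when $\alpha=1$. □

By the continuation theorem of Leray and Schauder [15], the connected set of solutions $(\beta,U)$ through $(0,0)$ either is unbounded or reaches $\beta=1$. The supremum in the hypothesis of Lemma 3.1 depends continuously on the solution, and (3.5) improves it to $2\varepsilon$. So (3.5) holds on the whole connected set. For fixed $T$ and $\nu$, the equation converts these bounds on $\Gamma^aU$ into bounds on $\Lambda^aU$. The set is therefore bounded, and there is a solution with $\beta=1$.

Let $T\to\infty$ and $\nu\to0$. By (3.5), a subsequence converges locally in $C^1$, and weakly in $L^2$ at each time, to a global solution of (1.1). The limit satisfies (3.5) and $U_2(0)=s$. Define $\Psi(s)=U_1(0)$. This proves Theorem 1.1 except for scattering, which comes next.

3.3. *Scattering and uniqueness.* Take $K$ even, $K\geq 22$, and set $k=K/2+3$.

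PROPOSITION 3.2. *Let $U$ solve* (1.1) *with $\|U(0)\|_{X^K}=\varepsilon\le2\varepsilon_0$.*

(a) *The solution exists, with $\|U\|_K\lesssim\varepsilon$, as long as $\varepsilon\log(2+t)$ is below a small constant.*

(b) *The solution exists as long as*

(3.6) $$\|\nabla U_1(t)\|\le\langle t\rangle^{-8b},$$

*and during that time*

(3.7) $$\|U\|_k\lesssim\varepsilon,\qquad\|U\|_K\lesssim\varepsilon\langle t\rangle^{C\varepsilon},\qquad\|\nabla U_1\|_k\lesssim\varepsilon^{2/3}\langle t\rangle^{-2b}.$$

*Proof.* Assume $\|U\|_k\le C_2\varepsilon$, with $C_2$ a large constant. Then (2.3), (2.4b), and (2.6) give $\|U\|_K\le C\varepsilon\langle t\rangle^{CC_2\varepsilon}$. This proves (a).

For (b), act on $\nabla U_1$ by a product of translations, rotations, and the dilation $(t,x)\mapsto e^{-y}(t,x)$, with parameters in $[0,1]^7$. At fixed $t$, this gives an $L^2$-valued function on a cube. Its supremum is $O(\langle t\rangle^{-8b})$, and its $C^{K-1}$ norm is $O(\varepsilon\langle t\rangle^{C\varepsilon})$. Its derivatives at the origin span the $\Gamma^a\nabla U_1$. Since $k/(K-1)\le2/3$, interpolation gives the third bound in (3.7).

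Then (2.7), with $\theta=0$ and $\Phi=\Gamma^aU$, yields $\frac d{dt}\|U\|_k^2\lesssim\varepsilon^{8/3}\langle t\rangle^{-1-b}$. This improves the assumption. □

Call such a solution *quiet* if (3.6) holds for all $t\ge0$. The solutions constructed in Section 3.2 are quiet.

PROPOSITION 3.3. *A quiet solution converges in $L^2$ to a free shear wave, and $\|U_1(t)\|\lesssim\langle t\rangle^{-b/6}$. Any two quiet solutions satisfy* (1.2).

*Proof.* Let $f(t)=e^{t\mathcal A}U(t)$. Then $\|tf'\|\lesssim1$. Applying (2.7) to $\Phi=e^{-t\mathcal A}\phi$ gives
$$|\langle f',\phi\rangle|\lesssim\langle t\rangle^{-1-b}\|\phi\|_{X^4}.$$
Let $\bar f$ be a smooth average of $f$ over intervals of length $h\le1$ in $\log t$. Then $\|f-\bar f\|\lesssim h$. The operator $e^{t\mathcal A}$ commutes with $\Gamma$, and $r\partial_r=S-t\partial_t$. So integration by parts gives $\|\bar f\|_{X^4}\lesssim h^{-4}$.

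For $1\le t\le t'\le2t$, take $\phi=\bar f(t')-\bar f(t)$. We find
$$\|f(t')-f(t)\|\lesssim h+t^{-b/2}h^{-2}.$$
With $h=t^{-b/6}$, it follows that $f$ converges in $L^2$ at the rate $t^{-b/6}$. By (3.6) the limit has no pressure part.

The difference $V$ of two quiet solutions satisfies $|\mathcal LV|\lesssim|\nabla U'||V|$, with $J=I$ and $Q=DN(G)$. By (2.5) and (3.7), the quantities $Q$, $\partial Q$, and $\nabla U'$ are $O(\varepsilon_0^{1/2}m)$. Also, $V$ converges to a free shear wave. Proposition 3.1 now gives (1.2). □

Theorem 1.1 is proved. For Theorem 1.2, it remains to show that a solution which is not quiet forms a shock.

## 4. Formation of shocks

Assume $\gamma\neq0$, and let $t_1$ be the first time at which equality holds in (3.6). Put
$$\delta=\langle t_1\rangle^{-8b},\qquad L=\delta^{-100},\qquad h=t^{-1/2},\qquad\tau=\log(t/t_1),\qquad\pi=\pi_1.$$
Since $\delta\lesssim\varepsilon_0$, the number $L$ is large.

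An even integer $n$ will be fixed in Section 4.4, and we then take $K\ge2n+14$. We write $X\preceq Y$ for $|X|\le L^CY$, where $C$ may depend on $n$ but not on $b$. For $t\ge t_1$ we have $h\lesssim L^{-1/(1600b)}$. Choosing $b$ after $n$, we may therefore assume $L^Ch\le L^{-2}$ for each of the finitely many exponents $C$ that occur. The number $\varepsilon_0$ is chosen last.

Introduce the rescaled unknown $Y$ by
$$U=h^2\Theta Y,\qquad\Theta=\pi+h(1-\pi),\qquad Y=ge+Y^\perp,\quad Y^\perp=(1-\pi)Y.$$
Here $g=\frac t2\,e\cdot U$ is the profile of the outgoing pressure wave.

4.1. *Compression.* Let $q=r-t$.

LEMMA 4.1. *At $t=t_1$, the number $d=\max\{-\gamma\partial_qg:\ -L\le q\le4L,\ \omega\in S^2\}$ satisfies $L^{-1/10}\le d\le1$. Moreover, $|\gamma\partial_qg|\le1$ on this set.*

*Proof.* By (2.4) and (3.7), on $|q|\le4L$ we have
$$|\partial_qg|+|\partial_q^2g|\lesssim\varepsilon_0,\qquad|g|\lesssim\langle q\rangle^{-1/2}+h,\qquad t|\nabla U_1|\lesssim|\partial_qg|+h.$$
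This gives the upper bounds.

By (2.4a), at least half of $\|\nabla U_1\|^2=\delta^2$ comes from the region $|q|\le C/\delta$, whose volume is $O(t^2/\delta)$. Hence $|\partial_qg|\gtrsim\delta^{3/2}$ at some point of that region. Since $\partial_q^2g$ is bounded, $|g|\gtrsim\delta^3$ at a nearby point of the same ray.

On this ray, $|g|$ is less than half as large at $q=\pm C'\delta^{-6}$, if $C'$ is large. So $\partial_qg$ takes values of both signs with modulus $\gtrsim\delta^9$. Finally, $\delta^9=L^{-9/100}$. □

4.2. *Characteristic coordinates.* For $-L\le y\le4L$, define outgoing characteristic surfaces $r=\rho(t,y,\omega)$ by
$$\partial_t\rho=c(U,\xi),\qquad\xi=\omega-\rho^{-1}\nabla_\omega\rho,\qquad\rho(t_1,y,\omega)=t_1+y.$$
Set $\varrho=\rho-t$ and $\mu=\partial_y\rho$. From now on we use the coordinates $(\tau,y,\omega)$ and the fields $Z=(\partial_\tau,\partial_y,\widetilde\Omega)$. These fields commute with $\pi$ and annihilate $e$. Only the range $0\le\tau\le3L^{1/10}$ will be needed.

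LEMMA 4.2. *On $\{\tau=0\}$ and on $\{y=4L\}$, we have $|Z^{\le n}(Y,\varrho)|\le L^{C_0}$ and $\mu\ge\frac12$, with $C_0$ depending only on $n$.*

*Proof.* At fixed $q$ we have $\partial_\tau=S-q\partial_r$. So (2.4) and (3.7) give polynomial bounds in $L$ for the derivatives of $Y$ in the variables $(\tau,q,\omega)$ at $\tau=0$. The equation for $\rho$ then determines its $\tau$-derivatives there. This proves the claim on $\{\tau=0\}$.

Cut off the initial displacement and velocity to $r\ge L/2$, leaving them unchanged for $r\ge L$. Let $U^\flat$ be the corresponding solution. By Hardy's inequality, the rescaled solution $U^\flat(Lt,Lx)$ has data of size $O(L^{-3/2})$ in $X^K$. By Proposition 3.2(a) and Lemma 2.1, $U^\flat$ exists for $\log t\le L$ and satisfies $|U^\flat|\lesssim L^{-1/2}(t+L)^{-1}$. For $t\ge t_1$ and $|q|\le5L$, the same results give
$$tU^\flat=O(L^{-1/2}),\qquad t^{3/2}(1-\pi)U^\flat=O(1),$$
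together with $n+3$ derivatives in $(\tau,q,\omega)$. By finite propagation speed, $U=U^\flat$ for $q\ge2L$.

Near $y=4L$, the function $\varrho$ therefore solves the Hamilton–Jacobi equation $\partial_\tau\varrho=t(c(U^\flat,\xi)-1)$. On the set $2L\le\varrho\le5L$, $|\nabla_\omega\varrho|\le1$, its Hamiltonian is $O(L^{-1/2})$ in $C^{n+3}$. For $\tau\le3L^{1/10}$ the characteristic flow is then close to the identity. Hence $\varrho-y=O(L^{-2/5})$ in $C^{n+1}$, and the claim follows. □

We construct the solution in the exterior of the surface $y=-L$, regardless of what happens inside. This surface is characteristic for the largest speed, so its exterior is a domain of determinacy. Beyond $y=4L$ the solution is $U^\flat$. On $-L\le y\le4L$ we make the bootstrap assumptions

(4.1) $$\mu>0,\qquad|Z^{\le l}(Y,\varrho)|\le L^{C_0+1},\qquad l=n/2+2.$$

While (4.1) holds and $\mu$ is bounded below, $U$ is small and has bounded gradient in the exterior region. The usual energy estimate then preserves its $H^K$ regularity. To continue $U$, extend it across the surface with small supremum norm and apply the local theory. To continue $\rho$, use the method of characteristics. It therefore suffices to improve the second bound in (4.1) and to show that $\min\mu$ reaches zero.

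4.3. *The rescaled equations.* In the new coordinates, (1.1) reads

(4.2) $$\partial_tU+\mu^{-1}\big(A(U,\xi)-c(U,\xi)\big)\partial_yU+\rho^{-1}A(U,\nabla_\omega)U=0.$$

Let $\mathcal O$ denote any smooth function of $h,\omega,Z^{\le1}(Y,\varrho)$ which, with its derivatives, is $\preceq1$ under (4.1).

Since $|e|^2=2$ and $e\cdot A(0,\xi')e=2\omega\cdot\xi'$, differentiation on the sphere gives

(4.3) $$\pi A(0,\nabla_\omega)(ge)=ge.$$

Apply to (4.2) the left eigenvector of $A(U,\xi)$ belonging to $c(U,\xi)$. The second term drops out. By (4.3), the leading part of the third term cancels the derivative of the factor $h^2$ in $U$. Together with (2.1), this gives

(4.4) $$\partial_\tau g=h\mathcal O,\qquad\partial_\tau\varrho=\gamma g+h\mathcal O.$$

Multiplying (4.2) by $h^{-4}\mu\Theta H$ gives the symmetric system

(4.5) $$\mu\mathcal R+A_1\partial_yY=0,\qquad\mathcal R=A_0\partial_\tau Y+hA_2(\nabla_\omega)Y+hA_3Y.$$

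Here
$$A_0=\Theta H\Theta,\qquad A_1=h^{-2}\Theta H\big(A(U,\xi)-c(U,\xi)\big)\Theta,\qquad hA_2(\xi')=\tfrac t\rho\,\Theta HA(U,\xi')\Theta,$$
for tangential $\xi'$.

The matrices $A_2,A_3$ are smooth, polynomially bounded functions of $h,\omega,Y,\varrho$. For $A_2$ this holds because $\pi A(0,\xi')\pi=0$, and for $A_3$ it follows from (4.3).

The symmetric matrix $H(A-c)$ is nonpositive, and it annihilates a vector of the form $e+h^2\mathcal O$. Its $\pi$-$\pi$ block is therefore $h^4\mathcal O$, and its off-diagonal blocks are $h^2\mathcal O$. Thus

(4.6) $$A_0=\pi+h\mathcal O\ge\tfrac12\pi,\qquad A_1=\bar A+h\mathcal O\le0,\qquad\bar A=A(0,\omega)-1\le-(1-c_2)(1-\pi).$$

The matrix $A_0$ is positive, and it depends on no derivatives of $(Y,\varrho)$. The only derivative on which $A_1$ depends is $\nabla_\omega\varrho$. From (4.4)–(4.6),

(4.7) $$\mathcal R=h\mathcal O,\qquad\partial_yY^\perp=h\mathcal O.$$

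LEMMA 4.3. *Let $\mu_*(\tau)=\min_{y,\omega}\mu$. Under* (4.1),

(4.8) $$d/2\le-\mu_*'\le2d\ \text{ a.e.},\qquad\Big|\frac{\gamma g_y}\mu\Big|\le\frac{3d}{\mu_*}+\frac4{1+\tau}.$$

*Proof.* Let $p=\gamma g_y|_{\tau=0}$, so that $-d\le p\le1$ and $\min p=-d$. By (4.4), both $\gamma g_y$ and $\mu_\tau$ differ from $p$ by $O(L^Ch(t_1))\ll d$. Hence $\mu=1+\tau(p+o(d))$. For $\tau>0$, every minimizer of $\mu$ therefore has $p=-d+o(d)$. This gives the first claim.

Where $p\le2d$, we have $|\gamma g_y|\le3d$. Elsewhere, $|\gamma g_y|\le2p$ and $\mu\ge1+\tau p/2$. □

In particular, $\tau\le2/d\le2L^{1/10}$ throughout.

4.4. *Energy estimates.* Put $\mathcal N=1+|Z^{\le n}(Y,\varrho)|$. Norms are now taken on $[-L,4L]\times S^2$.

PROPOSITION 4.1. *There is a constant $C_*$, independent of $n$, such that under* (4.1)
$$\int_0^\tau\|\mathcal N\|^2\,d\tau'\preceq\mu_*(\tau)^{-2C_*-1}.$$

*Proof.* For $1\le|a|\le n$, define
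$$\phi=Z^a\varrho,\qquad P=\mu^{-1}\partial_yY,\qquad V=Z^aY-\phi P.$$
Also let
$$\mathcal P=\mu A_0\partial_\tau+A_1\partial_y+h\mu A_2(\nabla_\omega),\qquad\mathcal T=\partial_\tau+\mathbf w\cdot\nabla_\omega,\qquad\mathbf w=\tfrac t\rho\,\partial_\xi c.$$
The tangential part of $\mathbf w$ is $h^2\mathcal O$. Write $\simeq$ for equality up to terms $\preceq h(\mathcal N+|\phi|/\mu_*)$. Differentiating the equation for $\rho$ gives

(4.9) $$\mathcal T\phi\simeq\gamma Z^ag=\tfrac\gamma2\,e\cdot V+\frac{\gamma g_y}\mu\,\phi.$$

Now apply $Z^a$ to (4.5). In every product, at most one factor has order above $l$. The fields $Z$ commute with $\bar A$ and $\pi$. So every commutator term carries a factor $h$, except those of the form $Z^{a'}\mu\,Z^{a''}\partial_\tau g$. For $|a''|<n$, these also carry one, by (4.4).

Derivatives of $\phi$ arise only from $\mu$ and from the dependence of $A_1$ on $\xi$. The latter contributes the matrix $-hA_2(\nabla_\omega\phi)+(\mathbf w\cdot\nabla_\omega\phi)A_0$. Thus
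$$\mathcal PZ^aY+(\partial_y\phi)\mathcal R+\mu\big[(\mathbf w\cdot\nabla_\omega\phi)A_0-hA_2(\nabla_\omega\phi)\big]P\simeq0.$$
Substitute $Z^aY=V+\phi P$. Since $A_1P=-\mathcal R$, the terms in $\partial_y\phi$ cancel. The terms in $A_2(\nabla_\omega\phi)$ cancel as well. We are left with
$$\mathcal PV+\phi\,\mathcal PP+(\mathcal T\phi)A_0\partial_yY\simeq0.$$

To compute $\mathcal PP$, use
$$\mu\partial_\tau P=\partial_\tau\partial_yY-\mu_\tau P,\qquad A_1\partial_yP=-\partial_y\mathcal R-(\partial_yA_1)P.$$
These give $\mathcal PP+\mu_\tau A_0P\preceq h/\mu_*$. We also have $\mu_\tau-\gamma g_y\preceq h$ and $A_0\partial_yY-g_ye\preceq h$. Combining these facts with (4.9), we obtain

(4.10) $$\mathcal PV+\gamma g_y\,\pi V\simeq0.$$

Multiply (4.10) by $\exp(y/L)V$ and integrate. The boundary term at $y=-L$ has a favorable sign, because $A_1\le0$. The term at $y=4L$ is $\preceq1$, by Lemma 4.2. By (4.6), the derivative of the weight produces a positive multiple of $L^{-1}\|V^\perp\|^2$. Since $\partial_\tau(\mu A_0)-\gamma g_y\pi\preceq h$, the energy
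$$\mathcal E=\int\exp(y/L)\,\mu\,A_0V\cdot V\,dy\,d\omega$$
satisfies
$$\mathcal E'+\frac{1}{CL}\|V^\perp\|^2\le C\Big\|\frac{g_y}\mu\Big\|_\infty\mathcal E+L^{C'}h\Big(\|\mathcal N\|^2+\frac{\|\phi\|^2}{\mu_*^2}\Big)+L^{C'}.$$
Here $C$ is independent of $n$.

Let $\mathcal F$ be the sum over $a$ of $\mathcal E+d^2\|\phi\|^2/\mu_*$. We have $\|\pi V\|^2\lesssim\mathcal E/\mu_*$. So (4.8) and (4.9) give
$$\Big(\frac{d^2\|\phi\|^2}{\mu_*}\Big)'\le C\Big(\frac d{\mu_*}+\frac1{1+\tau}\Big)\Big(\mathcal E+\frac{d^2\|\phi\|^2}{\mu_*}\Big)+L^{C'}h\Big(\|\mathcal N\|^2+\frac{\|\phi\|^2}{\mu_*^2}\Big),$$
again with $C$ independent of $n$. From the definition of $V$,

(4.11) $$\|\mathcal N\|^2+\sum_a\frac{\|\phi\|^2}{\mu_*^2}\preceq1+\frac{\mathcal F}{\mu_*}+\sum_a\|V^\perp\|^2.$$

The terms with a factor $h$ can therefore be absorbed, and we arrive at
$$\mathcal F'+\frac1{2CL}\sum_a\|V^\perp\|^2\le C_*\Big(\frac d{\mu_*}+\frac1{1+\tau}\Big)\mathcal F+L^{C'}.$$
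By (4.8), $\int_0^\tau d/\mu_*\le2\log(1/\mu_*)$. Gronwall's inequality, Lemma 4.2, and (4.11) finish the proof. □

We now close the bootstrap. The Sobolev inequality and Lemma 4.2 give $Z^{\le n-3}(Y,\varrho)\preceq\mu_*^{-C_*-1}$ on $[0,\tau]$. Fix $n$ so large that $2(C_*+1)/(n-3-l)\le\frac12$. We claim that

(4.12) $$Z^{\le l+2}(Y,\varrho)\preceq\mu_*^{-1/2}.$$

If $\mu_*\ge\frac12$, this is immediate. Otherwise $\tau\ge\frac14$ by (4.8), and the claim follows by interpolation with (4.1) on $[0,\tau]\times[-L,4L]\times S^2$.

Let $|a|\le l$. By (4.4), (4.7), and (4.12), the quantities
$$\partial_\tau Z^ag,\qquad\partial_\tau Z^a\varrho-\gamma Z^ag,\qquad\partial_y\partial_\tau Z^aY^\perp$$
are all $\preceq h\mu_*^{-1/2}$. Moreover, $\int\mu_*^{-1/2}d\tau\le4/d$. Integrate the third quantity in $y$ from $4L$, and then integrate all three in $\tau$. With Lemma 4.2, this gives $|Z^{\le l}(Y,\varrho)|\lesssim L^{C_0+1/10}$, which improves (4.1).

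The solution thus continues until $\mu_*$ vanishes, and this happens at some $\tau\le2/d$. Up to that time, $U\preceq1/t$ in the exterior region. At a minimizer of $\mu$,
$$|\partial_r(e\cdot U)|=\frac{2|g_y|}{t\mu}\ge\frac d{|\gamma|\,t\mu_*}\longrightarrow\infty.$$
The solution forms a shock, and Theorem 1.2 is proved. □

## 5. Proof of the volume identity

By Section 4, a global solution $U$ is quiet. Choose an even function $\psi\in C_0^\infty(-1,1)$ with $\psi(0)=1$ and $\int\psi\,dq=\int q^2\psi\,dq=0$. Define
$$\Phi(t,x)=\int_{S^2}\psi(x\cdot\omega-t)\,e(\omega)\,d\omega,\qquad\mathsf k(t,x)=\int_{S^2}\psi'(x\cdot\omega-t)\,\omega\otimes\omega\,d\omega.$$
Averaging $e(\omega)$ over rotations about $x$ gives a quadratic polynomial in $x\cdot\omega$. By the moment conditions, $\Phi$ and $\mathsf k$ are therefore supported in $|r-t|\le1$. Also $|\mathsf k|\lesssim\langle t\rangle^{-1}$.

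For $R\ge1$, the field $\Phi_R=\Phi(t/R,x/R)$ is a free pressure wave of finite energy. So $\langle U,\Phi_R\rangle\to0$ as $t\to\infty$, by Proposition 3.3. Differentiating this pairing with (1.1), and putting $t=R\beta$, we obtain

(5.1) $$-\langle U(0),\Phi_R(0)\rangle=\int_0^\infty I_R(\beta)\,d\beta,\qquad I_R(\beta)=\int N(G(R\beta,x)):\mathsf k(\beta,x/R)\,dx.$$

We let $R\to\infty$. Since $\psi$ is even, $\Phi_R(0)$ has zero velocity. For pressure fields, $\int\mathbb AG:G'=\int\operatorname{tr}G\operatorname{tr}G'$. Hence

(5.2) $$\langle U(0),\Phi_R(0)\rangle=\int\operatorname{div}u(0,x)\int_{S^2}\psi(x\cdot\omega/R)\,d\omega\,dx\longrightarrow4\pi\int\operatorname{div}u(0,x)\,dx.$$

The functions $I_R$ are uniformly bounded. For large $\beta$, the integrand of $I_R$ is supported in the shell $|r-t|\le t/\beta$, which has volume $O(t^3/\beta)$. There $|U_2|^2\lesssim t^{-3}$, by (2.4c). In addition, $\|U_1\|^2\lesssim\beta^{-b/3}$. Thus $|I_R(\beta)|\lesssim\langle\beta\rangle^{-1-b/3}$, uniformly in $R$.

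A free shear wave of finite energy has a radiation field [14]. By Proposition 3.3, there is therefore $F\in L^2(\mathbb R\times S^2)$, with $F(q,\xi)\perp\xi$, such that
$$U(t,r\xi)-r^{-1}\big(-c_2F,\ F\otimes\xi\big)(r-c_2t,\xi)\longrightarrow0\quad\text{in }L^2(\mathbb R^3).$$
Conservation of energy gives $E=c_2^2\|F\|_{L^2}^2$. The cubic part of $N$ tends to zero in $L^1$. So, for fixed $\beta>0$,
$$I_R(\beta)\longrightarrow\frac12\iint B\big(F\otimes\xi,\ F\otimes\xi,\ \mathsf k(\beta,c_2\beta\xi)\big)\,dq\,d\xi.$$
Finally, since $\psi(0)=1$,
$$\int_0^\infty\mathsf k(\beta,c_2\beta\xi)\,d\beta=\int_{S^2}\frac{\omega\otimes\omega}{1-c_2\,\xi\cdot\omega}\,d\omega.$$
By dominated convergence, the right side of (5.1) tends to $\frac12\kappa\|F\|_{L^2}^2=\kappa E/(2c_2^2)$. Together with (5.2), this is the identity of Theorem 1.3. The remaining assertion follows from Theorem 1.2, because $E>0$ for nonzero small data. □
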